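\documentclass[12pt, oneside, notitlepage]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[Random wave statistics for magnetic Laplacians]{Random wave statistics for magnetic Laplacians on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study eigenfunctions of the magnetic Laplacian with constant field on an arbitrary closed hyperbolic surface, near the critical energy $E_c$. Let $1/k$ be the semiclassical parameter. We prove that every sequence of eigenfunctions with energy $E_c+o(k^{-2/3})$ has, at the scale of the wavelength, the two-point and four-point functions of Berry's Gaussian random wave. In particular, the fourth moment tends to $2$, and the mass equidistributes in almost all balls down to the Planck scale. The exponent $2/3$ is optimal, and we find the sharp $L^p$ bounds across this transition for $p\leq 4$. In a smaller window, we show that the $L^p$ norms remain bounded for every $p<6$.
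\end{abstract}

\maketitle

\section{Introduction}

Berry's conjecture \cite{Berry} predicts that the eigenfunctions of a chaotic system behave like Gaussian random waves. Quantum Unique Ergodicity (QUE) is the macroscopic part of this prediction. For magnetic Laplacians on hyperbolic surfaces, QUE holds at the critical energy \cite{Zelditch}, and Charles and Lefeuvre \cite{CL} obtained a polynomial rate. The present article concerns the microscopic part. Its main result is Theorem \ref{thm:berry}, which verifies Berry's conjecture up to the fourth moment for all eigenfunctions in an optimal window around the critical energy.

\subsection{Setting}

Consider a closed connected oriented hyperbolic surface $\Sigma$, and a Hermitian line bundle $L\to\Sigma$ with a unitary connection whose curvature is $-iB$ times the area form, for a constant $B>0$. We write $\Delta_k:=\frac12\nabla^*\nabla$ for the magnetic Laplacian on $L^{\otimes k}$, and $\Delta\geq0$ for the Laplacian on functions. The measures on $\Sigma$ and on its unit tangent bundle $S\Sigma$ are normalized to have mass $1$.

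The \emph{critical energy} is $E_c:=B^2/2$. The magnetic flow is periodic below $E_c$, conjugate to the horocyclic flow at $E_c$, and Anosov above $E_c$. The spectrum of $\Delta_k$ begins with the \emph{Landau levels}
\begin{equation}\label{eq:landau}
kB(n+\tfrac12)-\tfrac12n(n+1),\qquad 0\leq n<\lfloor kB\rfloor,
\end{equation}
see \cite{IL} or \cite[Proposition 2.8]{CL}. We study eigenfunctions
\begin{equation}\label{eq:eigen}
k^{-2}\Delta_ku_k=(E_c+\eps_k)u_k,\qquad \|u_k\|_{L^2}=1 .
\end{equation}

A point $z=(x,v)\in S\Sigma$ identifies $T_x\Sigma$ with $\R^2$. For $y\in\R^2$, let $u_k^z(y)\in L_x^{\otimes k}$ be the value of $u_k$ at $\exp_x(y/kB)$, brought back to $x$ by parallel transport along the geodesic. In the formulation of \cite{ABL,Ingremeau}, Berry's conjecture says that, for $z$ uniformly distributed, $u_k^z$ converges in law (modulo a constant phase) to the complex Gaussian field with covariance
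\[
\mc J(y,y'):=J_0(|y-y'|),
\]
where $J_0$ is the Bessel function.

\subsection{Main results}

The following holds on every surface $\Sigma$, without passing to a subsequence.

\begin{theorem}[Random wave statistics]\label{thm:berry}
Let $(u_k)$ satisfy \eqref{eq:eigen} with $\eps_k=o(k^{-2/3})$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{\textbf{Gaussian fourth moments.}} Locally uniformly in $y_1,\dots,y_4\in\R^2$,
\[
\int_{S\Sigma}u_k^z(y_1)u_k^z(y_2)\overline{u_k^z(y_3)u_k^z(y_4)}\dd z\to\mc J(y_1,y_3)\mc J(y_2,y_4)+\mc J(y_1,y_4)\mc J(y_2,y_3).
\]
In particular, $\int_\Sigma|u_k|^4\to2$.
\item \emph{\textbf{Local autocorrelation.}} For all $y'\in\R^2$,
\[
\lim_{R\to\infty}\lim_{k\to\infty}\int_{S\Sigma}\Big|\frac1{\pi R^2}\int_{|y|\leq R}u_k^z(y+y')\overline{u_k^z(y)}\dd y-J_0(|y'|)\Big|^2\dd z=0.
\]
\item \emph{\textbf{Equidistribution down to the Planck scale.}} For all radii $\varrho_k\to0$ such that $k\varrho_k\to\infty$,
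\[
\int_\Sigma\Big|\frac1{\vol B(x,\varrho_k)}\int_{B(x,\varrho_k)}|u_k|^2-1\Big|^2\dd x\to0.
\]
\end{enumerate}
\end{theorem}

Item (ii) is the form in which Berry predicted the Bessel function. QUE holds as soon as $\eps_k\to0$. The random wave behaviour, however, stops at the scale $k^{-2/3}$:

\begin{theorem}[The transition]\label{thm:transition}
Set $\mathbf m_k:=1+k^{1/2}|\eps_k|^{3/4}$. There exists $C>0$ such that, in the range $|\eps_k|\leq E_c/8$:
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{\textbf{Upper bound.}} Every solution of \eqref{eq:eigen} satisfies $\|u_k\|_{L^p}\leq C\mathbf m_k^{1/2-1/p}$ for $2\leq p\leq4$.
\item \emph{\textbf{Sharpness.}} Every Landau level contains a normalized eigenfunction with mass at least $1/C$ on a set of volume at most $C/\mathbf m_k$.
\end{enumerate}
\end{theorem}

By H\"older's inequality, the eigenfunctions in (ii) saturate (i). Theorem \ref{thm:berry} therefore fails for $\eps_k\sim-Ak^{-2/3}$ if $A$ is a large constant.

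Closer to $E_c$, we can control all exponents up to $p=6$, the critical exponent in Sogge's estimates \cite{Sogge}.

\begin{theorem}[Bounded $L^p$ norms]\label{thm:six}
Let $(u_k)$ satisfy \eqref{eq:eigen} with $\eps_k=\mc O(k^{-10/7})$. For all $\epsilon>0$ there exists $C_\epsilon>0$ such that for all $k\geq1$ and $A\geq1$,
\[
\vol\{|u_k|>A\}\leq C_\epsilon A^{-6+\epsilon},\qquad \|u_k\|_{L^6}\leq C_\epsilon k^\epsilon.
\]
In particular, $\sup_k\|u_k\|_{L^p}<\infty$ for every $p<6$.
\end{theorem}

We do not expect the exponent $10/7$ to be optimal. We also stress that the full conjecture of Berry is not proved here: we do not identify the moments of order six and higher, nor the limit law.

\subsection{Literature}

For Laplace eigenfunctions on hyperbolic surfaces, all $L^p$ norms are conjectured to grow more slowly than any power of the eigenvalue \cite{Sarnak}. On a general surface, only logarithmic gains over Sogge's bounds are known \cite{HS}; see \cite{HH} for recent power gains in the arithmetic case. Gaussian fourth moments have been established for dihedral Maass forms \cite{HK}, for Eisenstein series \cite{DK}, and for Hecke--Maass forms under the generalized Lindel\"of hypothesis \cite{BK}. These proofs go through $L$-functions. For the flat torus, see \cite{Zygmund,Bourgain}. To our knowledge, Theorem \ref{thm:berry} is the first deterministic result of this kind for a non-arithmetic system with mixing classical dynamics.

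In the magnetic setting, Chabert and Lefeuvre \cite{ChL} derived from \cite{CL} small power gains over the H\"ormander--Sogge bounds when $\eps_k=\mc O(k^{-\ell})$. They showed that these bounds are saturated at any fixed energy below $E_c$, and asked about the transition between the two regimes. Theorem \ref{thm:transition} answers this question for $p\leq4$.

The closest earlier result is due to Bernstein and Reznikov \cite{BR05,BR10}. They proved that the $K$-types of a \emph{fixed} spherical automorphic representation are bounded in $L^4$. This is the case of Theorem \ref{thm:transition}, item (i), where $L$ is the canonical bundle and $k^2\eps_k$ is a positive constant. In the same case, Reznikov \cite{Reznikov} obtained the pointwise bound $k^{1/3+\epsilon}$. By Bernstein's inequality, Theorem \ref{thm:six} gives this bound throughout its window.

Several tools are borrowed. The ladder of \S\ref{ss:ladder} is the one used to construct microlocal lifts \cite{Wolpert}. Comparing the different ways of pairing four automorphic functions, and using the positivity of $|u_k|^2$, are ideas from \cite{BR05,BR10}; the first also underlies the conformal bootstrap \cite{KMP,Adve}. Lemma \ref{lem:orth} is a version of Zygmund's argument \cite{Zygmund}. Theorem \ref{thm:six} rests on the decoupling theorem of Bourgain and Demeter \cite{BD}, and the weighted form in which we iterate it is modelled on \cite{GIOW,GMW}.

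\subsection{Organization of the paper}

In \S\ref{s:background}, we embed $u_k$ in a ladder of eigenfunctions $(e_m)$ indexed by the strength of the field. The densities $|e_m|^2$ solve a discrete wave equation in which $m$ plays the role of time. In \S\ref{s:ladder}, we prove a decay estimate for this equation and deduce the sharp $L^4$ bound. In \S\ref{s:decoupling}, we prove a weighted $L^6$ estimate. The three theorems are proved in \S\ref{s:proofs}.

\section{Background}\label{s:background}

This section has three parts:
\begin{itemize}
\item \S\ref{ss:auto} lifts sections of $L^{\otimes k}$ to automorphic functions;
\item \S\ref{ss:ladder} introduces the ladder and computes its products;
\item \S\ref{ss:known} states the results that we take from the literature.
\end{itemize}
We write $\lesssim$ and $\asymp$ for inequalities up to constants independent of $k$ and of the eigenfunction. The symbol $\delta_\alpha$ equals $1$ if $\alpha=0$, and $0$ otherwise.

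\subsection{Automorphic functions}\label{ss:auto}

Write $S\Sigma=\Gamma\backslash G$, where $G$ is the universal cover of $\mathrm{PSL}(2,\R)$. We use the left-invariant vector fields
\[
X=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad U_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
together with $X_\perp=\frac12(U_++U_-)$ and $V=\frac12(U_+-U_-)$. Set $R_\theta=\exp(\theta V)$ and $a_T=\exp(X\log T)$, so that $\Ad(a_T)U_\pm=T^{\pm1}U_\pm$.

A function $f$ on $G$ is \emph{automorphic} if $f(\gamma g)=\chi(\gamma)f(g)$ for some unitary character $\chi$ of $\Gamma$. Then $|f|$ descends to $S\Sigma$. We denote its $L^p$ norm by $\|f\|_p$, and set $\|f\|=\|f\|_2$. We say that $f$ has \emph{weight} $m$ if $iVf=mf$. Define
\[
\eta_\pm:=iX_\perp\mp X,\qquad \mc C:=V^2-X^2-X_\perp^2 .
\]
The derivations $\eta_\pm$ shift the weight by $\pm1$ and commute with the Casimir operator $\mc C$. They satisfy
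\begin{equation}\label{eq:eta}
\eta_+^*=\eta_-,\qquad \eta_\pm\bar f=-\overline{\eta_\mp f},\qquad \eta_\mp\eta_\pm=\mc C+m(m\pm1)\ \text{ in weight } m.
\end{equation}
For a given character and weight, $\mc C$ is elliptic, selfadjoint and bounded below. On functions on $\Sigma$, it equals $\Delta$.

Let $b:=kB$. Pull $L^{\otimes k}$ back to $S\Sigma$, and add to its connection $\pm ib$ times the Levi-Civita connection form. For one choice of sign the result is flat, and horizontal derivatives are unchanged. Thus, after complex conjugation if necessary, sections of $L^{\otimes k}$ are the automorphic functions of weight $b$ for a certain character, and $2\Delta_k=-X^2-X_\perp^2=\mc C+b^2$.

\subsection{The ladder of an eigenfunction}\label{ss:ladder}

Equation \eqref{eq:eigen} reads $\mc Cu_k=\sigma u_k$. Here and below,
\[
\sigma:=2k^2\eps_k,\qquad r:=(1+|\sigma|)^{1/2},\qquad c_m:=(\sigma+m(m+1))^{1/2}.
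\]
Notice that $\mathbf m_k\asymp1+r^{3/2}/b$. In all three theorems we may assume that $k$ is large, and then $b\geq2r$. By \eqref{eq:eta}, the relations
\[
e_b=u_k,\qquad \eta_+e_m=c_me_{m+1},\qquad \eta_-e_{m+1}=c_me_m
\]
define functions $e_m$ of weight $m\in b+\Z$ and norm $1$. The ladder stops if some $c_m$ vanishes, which does not happen for $m\geq r$. The $e_m$ form an orthonormal basis of the irreducible representation generated by $u_k$ under right translations. For real $m\geq2r$,
\begin{equation}\label{eq:cm}
c_m=m+\tfrac12+\kappa(m),\qquad |\kappa^{(j)}(m)|\leq C_jr^2m^{-1-j}.
\end{equation}

For $\alpha\in\Z$, set $\rho_m^\alpha:=e_m\overline{e_{m-\alpha}}$. This is a function of weight $\alpha$ on $S\Sigma$. We write $\rho_m:=\rho_m^0=|e_m|^2$.

\begin{lemma}\label{lem:products}
Fix $\alpha\in\Z$ and set $s_m:=(c_mc_{m-\alpha})^{1/2}$. For $m,n\geq2r+|\alpha|+1$:
\begin{align}
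\mc C\rho_m^\alpha&=-s_m^2(\rho^\alpha_{m+1}-\rho^\alpha_m)+s_{m-1}^2(\rho^\alpha_m-\rho^\alpha_{m-1})+q_m\rho^\alpha_m,\label{eq:wave}\\
\eta_-\eta_+(e_me_n)&=(c_m^2+c_n^2)e_me_n+c_mc_{n-1}e_{m+1}e_{n-1}+c_{m-1}c_ne_{m-1}e_{n+1},\label{eq:pair}\\
\eta_+(e_m^2)&=\eta_-(e_{m+1}^2).\label{eq:square}
\end{align}
Here $q_m=\mc O(r^2/m^2)$ is real, and $s_m-s_{m-1}=1+\mc O(1/m+r^2/m^2)$.
\end{lemma}

\begin{proof}
The Leibniz rule gives \eqref{eq:pair}, and both sides of \eqref{eq:square} equal $2c_me_me_{m+1}$. Similarly,
\[
\eta_+\rho_m^\alpha=c_m\rho_{m+1}^{\alpha+1}-c_{m-\alpha-1}\rho_m^{\alpha+1},\qquad
\eta_-\rho_m^{\alpha+1}=c_{m-1}\rho_{m-1}^\alpha-c_{m-\alpha-1}\rho_m^\alpha .
\]
Composing these and using $c_m^2-c_{m-1}^2=2m$, we obtain \eqref{eq:wave} with
\[
q_m=\tfrac12(c_m-c_{m-\alpha})^2+\tfrac12(c_{m-1}-c_{m-\alpha-1})^2-\alpha^2 .
\]
The two estimates follow from \eqref{eq:cm}.
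\end{proof}

Given $\psi\in C_c^\infty(\R)$, $m\geq4r$ large and $1\leq N\leq m^{1/2}$, define
\[
\rho^\alpha_{m,N}:=N^{-1}\sum_{n\in\Z}\psi(n/N)\rho^\alpha_{m+n}.
\]
Summing by parts twice in \eqref{eq:wave}, we find
\begin{equation}\label{eq:smooth}
\|\mc C\rho^\alpha_{m,N}\|\lesssim m^2N^{-2}\max_{|n|\lesssim N}\|\rho^\alpha_{m+n}\| .
\end{equation}

\subsection{Known results}\label{ss:known}

On $\Sigma$, the function $e_m$ is locally a solution of a semiclassical magnetic Helmholtz equation, with parameter $1/m$, unit field, and energy $\frac12(1+\sigma/m^2)$. For $m\geq2r$ this energy lies in $[3/8,5/8]$. The semiclassical form \cite{KTZ} of Sogge's estimate gives $\|e_m\|_6\lesssim m^{1/6}$. By interpolation,
\begin{equation}\label{eq:sogge}
\|\rho_m\|^2=\|e_m\|_4^4\lesssim m^{1/2},\qquad m\geq2r.
\end{equation}

By \cite[Theorem 1.1, item (ii)]{CL}, if $\eps_k\to0$, then $u_k$ converges semiclassically to the Liouville measure on $\{|\xi|=B\}$. We use this as follows.

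\begin{lemma}\label{lem:que}
If $\eps_k\to0$, then for fixed $n,\alpha\in\Z$, the function $\rho^\alpha_{b+n}$ converges to the constant $\delta_\alpha$ in the sense of distributions.
\end{lemma}

\begin{proof}
We have $e_{b+n}=(1+o(1))D_nu_k$, where $D_n=(\eta_\pm/b)^{|n|}$ and the sign is that of $n$. For $\phi\in C^\infty(S\Sigma)$ of weight $\alpha$, it follows that $\langle\rho^\alpha_{b+n},\phi\rangle=\langle D_{n-\alpha}^*\bar\phi D_nu_k,u_k\rangle+o(1)$. This operator is a semiclassical differential operator on $L^{\otimes k}$. Its principal symbol on $\{|\xi|=B\}\simeq S\Sigma$ is $\bar\phi$, up to an isometry of the fibers. The limit is therefore $\int\bar\phi$.
\end{proof}

Finally, we need the decoupling theorem for the parabola \cite[Theorem 1.1]{BD}, in its standard local form.

\begin{theorem}[Bourgain--Demeter]\label{thm:bd}
Let $K\geq1$ be an integer and $\omega_K(\xi):=(1+|\xi|/K^2)^{-100}$. For $1\leq j\leq K$, let $F_j$ be the Fourier transform of a complex measure supported within $\mc O(K^{-2})$ of the arc $\{(s,-s^2):\frac{j-1}K\leq s\leq\frac jK\}$. Then for all $\epsilon>0$,
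\[
\int_{|\xi|\leq K^2}\Big|\sum_jF_j\Big|^6\dd\xi\leq C_\epsilon K^\epsilon\Big(\sum_j\Big(\int_{\R^2}|F_j|^6\omega_K\dd\xi\Big)^{1/3}\Big)^3 .
\]
\end{theorem}

\section{Propagation along the ladder}\label{s:ladder}

The $L^4$ bound of \S\ref{ss:l4} results from two facts:
\begin{itemize}
\item The low frequencies of $\rho_m^\alpha$ decay like $m^{-1/2}$ (\S\ref{ss:decay});
\item The norm of $\rho_m$ is controlled by its low frequencies (\S\ref{ss:orth}).
\end{itemize}
The constants may depend on $\alpha$.

\subsection{Decay estimate}\label{ss:decay}

\begin{proposition}\label{prop:decay}
For all $\alpha\in\Z$, there exists $C_0\geq|\alpha|+4$ such that for all $m\geq m_0\geq C_0r$,
\[
\|\one_{[C_0,m_0^2/2]}(\mc C)\rho_m^\alpha\|^2\lesssim\frac{m_0}m\max_{m_0\leq n\leq2m_0}\|\rho_n^\alpha\|^2 .
\]
\end{proposition}

\begin{proof}
We may assume $m\geq2m_0$. Let $\phi$ have weight $\alpha$ and satisfy $\mc C\phi=\lambda\phi$, with $C_0\leq\lambda\leq m_0^2/2$. Let $y_n$ be the real (or imaginary) part of $\langle\rho_n^\alpha,\phi\rangle$, and $p_n:=s_n^2(y_{n+1}-y_n)$. By \eqref{eq:wave}, for $n\geq m_0$,
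\begin{equation}\label{eq:ode}
p_n-p_{n-1}=-(\lambda-q_n)y_n .
\end{equation}
Consider the energy
\[
\mc E_n:=p_n^2/s_n+\lambda s_ny_ny_{n+1}+\tfrac12p_n(y_n+y_{n+1}).
\]
If $C_0$ is large, then $s_n\asymp n$ and $C_0\leq\lambda\leq s_n^2$. Substituting $y_{n+1}=y_n+p_n/s_n^2$, we see that
\[
\mc E_n\asymp p_n^2/n+\lambda ny_n^2,
\]
and that $\mc E_n\lesssim\mc E_{n-1}$. Now express both $\mc E_n$ and $\mc E_{n-1}$ in terms of $y_n,p_n,p_{n-1}$, and use \eqref{eq:ode}. This gives the identity
\begin{align*}
\mc E_n-\mc E_{n-1}={}&\frac12\Big(\frac{p_n}{s_n}-\frac{p_{n-1}}{s_{n-1}}\Big)^2+(s_n-s_{n-1}-1)\Big(\lambda y_n^2-\frac{p_np_{n-1}}{s_ns_{n-1}}\Big)\\
&+q_ny_n\Big(y_n+\frac{p_n}{s_n}+\frac{p_{n-1}}{s_{n-1}}\Big).
\end{align*}
By \eqref{eq:ode}, the first term is $\mc O(\lambda^2y_n^2/n^2+p_{n-1}^2/n^4)=\mc O(\lambda n^{-3}\mc E_{n-1})$. By Lemma \ref{lem:products}, the other two are $\mc O((n^{-2}+r^2n^{-3})\mc E_{n-1})$. Since $\lambda,r^2\leq m_0^2$, these relative errors have a bounded sum over $n\geq m_0$. Hence $\mc E_m\lesssim\mc E_n$ for all $n\in[m_0,2m_0]$.

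Let $\chi$ be a cutoff supported in $(1,2)$ and equal to $1$ on $[4/3,5/3]$. Multiply \eqref{eq:ode} by $\chi(n/m_0)^2y_n$, sum by parts and apply the Cauchy--Schwarz inequality. We obtain
\[
\sum_{4m_0/3\leq n\leq5m_0/3}p_n^2/n^2\lesssim\lambda\sum_{m_0\leq n\leq2m_0}y_n^2 .
\]
The mean of $\mc E_n$ over $[4m_0/3,5m_0/3]$ is thus bounded by a constant times the right-hand side. Consequently $my_m^2\lesssim\sum_{m_0\leq n\leq2m_0}y_n^2$. It remains to sum over an orthonormal basis of eigenfunctions $\phi$.
\end{proof}

\subsection{An orthogonality lemma}\label{ss:orth}

\begin{lemma}\label{lem:orth}
Let $A$ be a symmetric operator on a Hilbert space, and let $f_n=f_{-n}$ be vectors in its domain. Assume that $\|f_n\|\leq M$ and $\|Af_n-f_{n+1}-f_{n-1}\|\leq\tau$ for $|n|\leq N$. Then
\[
\|f_0\|^2\lesssim N^{-1}\sum_{|n|\leq N}\|f_n\|^2+N^2\tau M .
\]
\end{lemma}

\begin{proof}
Let $\gamma(i,j):=\langle f_i,f_j\rangle$. By the symmetry of $A$, for $|i|,|j|\leq N$,
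\[
|\gamma(i+1,j)+\gamma(i-1,j)-\gamma(i,j+1)-\gamma(i,j-1)|\leq2\tau M .
\]
Take $i,j$ even in $[0,N]$, and set $n=(i+j)/2$, $n'=(i-j)/2$. Summing the previous relation over the rectangle with vertices $(0,0)$, $(n,n)$, $(i,j)$, $(n',-n')$ gives
\[
\|f_0\|^2+\langle f_i,f_j\rangle=\|f_n\|^2+\|f_{n'}\|^2+\mc O(N^2\tau M).
\]
Now average over $i$ and $j$, and use $\sum_{i,j}\langle f_i,f_j\rangle\geq0$.
\end{proof}

\subsection{The $L^4$ bound}\label{ss:l4}

\begin{proposition}\label{prop:l4}
We have the two estimates:
\begin{enumerate}[label=\emph{(\roman*)}]
\item For $m\geq2r$, $\|e_m\|_4^4\lesssim1+r^{3/2}/m$.
\item For $m\geq C_0r$ and $\Lambda\geq1$, $\|\one_{[C_0,\Lambda^2]}(\mc C)\rho_m^\alpha\|^2\lesssim(\Lambda+r^{3/2})/m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $C_1$ be a large constant. For $m\leq C_1r$, the claim follows from \eqref{eq:sogge}. Assume $m>C_1r$ and set $N:=\lfloor m^{1/6}\rfloor$. We apply Lemma \ref{lem:orth} twice:
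\begin{itemize}
\item to $f_n=\frac12(\rho_{m+n}+\rho_{m-n})$ and $A=2-c_m^{-2}\mc C$, using \eqref{eq:wave};
\item for each $|i|\leq N$, to $f_n=e_{m+i+n}e_{m+i-n}$ and $A=c_m^{-2}\eta_-\eta_+-2$, using \eqref{eq:pair}.
\end{itemize}
In both cases \eqref{eq:sogge} gives $M\lesssim m^{1/4}$ and $\tau\lesssim Nm^{-3/4}$, so that $N^2\tau M\lesssim1$. In the second case, $\|f_n\|^2=\langle\rho_{m+i+n},\rho_{m+i-n}\rangle$. Choose $\psi\geq\one_{[-2,2]}$. As the functions $\rho_n$ are nonnegative,
\[
\|\rho_m\|^2\lesssim1+N^{-2}\sum_{|i|,|n|\leq N}\langle\rho_{m+i+n},\rho_{m+i-n}\rangle\lesssim1+\|\rho^0_{m,N}\|^2 .
\]

Set $m_0:=\max(m^{23/24},C_0r)$, and split $\rho^0_{m,N}$ according to the spectrum of $\mc C$. The part below $C_0$ is bounded, since $\|\rho^0_{m,N}\|_1\lesssim1$. The part above $m_0^2/2$ is bounded, since $\|\mc C\rho^0_{m,N}\|\lesssim m^{23/12}$ by \eqref{eq:smooth} and \eqref{eq:sogge}. Proposition \ref{prop:decay} applies to the remaining part. We conclude that there is $m'\in[m_0,2m_0]$ such that
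\[
m\|\rho_m\|^2\lesssim m+m'\|\rho_{m'}\|^2 .
\]
If $C_1$ is large enough, then either $m'\leq C_1r$ or $m'\leq m^{0.96}$. As $0.96^{10}<2/3$, after at most ten such steps we reach an index $m''$ with $2r\leq m''\leq\max(C_1r,m^{2/3})$. For this index, \eqref{eq:sogge} gives $m''\|\rho_{m''}\|^2\lesssim r^{3/2}+m$. This proves (i).

(ii) By (i) and H\"older's inequality, $\|\rho_n^\alpha\|^2\lesssim1+r^{3/2}/n$ for $n\geq C_0r$. This settles the case $m<2\Lambda$. Otherwise, apply Proposition \ref{prop:decay} with $m_0=\max(2\Lambda,C_0r)$.
\end{proof}

\section{A weighted $L^6$ estimate}\label{s:decoupling}

In this section we assume $r\lesssim b^{2/7}$, which is the hypothesis of Theorem \ref{thm:six}. We fix $1\leq N\leq b^{5/7}$ and set $\ell:=b/N$, so that $r\lesssim\ell$. Our aim is to prove:

\begin{proposition}\label{prop:weighted}
There exists a positive function $\mc G$ on $\Sigma$ such that:
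\begin{enumerate}[label=\emph{(\roman*)}]
\item For all $\epsilon>0$, $\int_\Sigma|u_k|^6\mc G^{-2}\leq C_\epsilon N^\epsilon$.
\item $\mc G\leq C+\mc G'$, where $\|\mc G'\|^2+\ell^{-2}\|\mc G'\|_\infty^2\leq C(\ell+r^{3/2})/b$.
\end{enumerate}
The constants are independent of $k$ and $N$.
\end{proposition}

The weight is constructed in \S\ref{ss:weight}. Items (i) and (ii) are proved in \S\ref{ss:induction} and \S\ref{ss:size}.

\subsection{Construction of the weight}\label{ss:weight}

Take $\psi\in C_c^\infty(\R)$ with $\psi(0)=1$, and set
\[
v:=N^{-1/2}\sum_n\psi(n/N)e_{b+n},\qquad f(z):=v(za_N),\qquad Y:=U_+-N^{-2}U_- .
\]
Let $h_t:=\exp(tY)=a_NR_{2t/N}a_N^{-1}$. For an interval $I$, define
\[
S_I(z):=\int_If(zh_t)e^{2i\ell t}\dd t.
\]
Projecting $v$ onto the weight $b$ gives
\begin{equation}\label{eq:rep}
S_{[0,\pi N]}(z)=\pi N^{1/2}u_k(za_N).
\end{equation}

\begin{lemma}\label{lem:symbols}
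If $D$ is a fixed product of the operators $Y+2i\ell$, $X/\ell$ and $U_-/\ell$, then $\|Df\|\lesssim1$.
\end{lemma}

\begin{proof}
On $v$, these operators become $2(V+ib)/N$, $X/\ell$ and $NU_-/\ell$. Let $\psi_m$ be the coefficient of $e_m$ in $v$. The first operator multiplies it by $-2i(m-b)/N$. Since $X=\frac12(\eta_--\eta_+)$ and $iU_-=\frac12(\eta_++\eta_-)-iV$, the coefficients of $e_m$ in $Xv$ and $iU_-v$ are
\[
\tfrac12(c_m\psi_{m+1}-c_{m-1}\psi_{m-1}),\qquad \tfrac12(c_m\psi_{m+1}+c_{m-1}\psi_{m-1})-m\psi_m .
\]
By \eqref{eq:cm} and Taylor's formula, these are sums of the same form as $v$. The new functions $\psi$ have bounded support, and all their derivatives are respectively $\mc O(b/N)=\mc O(\ell)$ and $\mc O(b/N^2+r^2/b)=\mc O(\ell/N)$. The claim follows by iteration.
\end{proof}

Let $P\subset G$ be the connected subgroup with Lie algebra $\R X\oplus\R U_-$. Equip it with the left-invariant metric for which $X,U_-$ are orthonormal, and with the corresponding measure. Let $|p|$ be the distance from $p$ to the identity. Notice that $|a_Tpa_T^{-1}|\leq|p|$ for $T\geq1$. Define
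\[
w(z):=1+\ell^2\sum_D\int_Pe^{-\ell|p|}|Df(zp)|^2\dd p,
\]
where $D$ runs over the products of at most three factors $X/\ell$, $U_-/\ell$. Then
\begin{equation}\label{eq:w}
\int_{S\Sigma}w\lesssim1,\qquad w(zp)\asymp w(z)\ \text{ if }|p|\lesssim\ell^{-1},\qquad |f|+\frac{|Xf|+|U_-f|}\ell\lesssim w^{1/2}.
\end{equation}
These follow from Lemma \ref{lem:symbols}, the triangle inequality, and the Sobolev inequality on a ball of radius $1/\ell$ in $P$. Finally, set
\[
W_I(z):=\int_Iw(zh_t)\dd t,\qquad \mc G(z):=\frac1{2\pi}\int_0^{2\pi}w(zR_\theta a_N^{-1})\dd\theta .
\]

\subsection{Induction on scales}\label{ss:induction}

\begin{proof}[Proof of Proposition \ref{prop:weighted}, item \emph{(i)}]
Write $jI$ for the interval with the same center as $I$ and $j$ times its length. For $|I|=T$, let
\[
Q(T):=\frac1T\int_{S\Sigma}\frac{|S_I|^6}{W_{3I}^2}.
\]
By invariance of the measure, this depends only on $T$. By \eqref{eq:rep}, $Q(\pi N)$ is a fixed multiple of $\int|u_k|^6\mc G^{-2}$. Let $K$ be a large integer. From $|S_I|^2\lesssim TW_I$ and the triangle inequality, we have
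\begin{equation}\label{eq:trivial}
Q(T)\lesssim T^3,\qquad Q(T)\leq K^5Q(T/K).
\end{equation}
We claim that, for $K^8\leq T\leq\pi N/K$,
\begin{equation}\label{eq:step}
Q(T)\leq C_\epsilon K^\epsilon Q(T/K)+C_{\epsilon,K}.
\end{equation}
Choosing $K$ such that $C_\epsilon\leq K^\epsilon$ and iterating, we deduce from \eqref{eq:trivial} and \eqref{eq:step} that $Q(\pi N)\leq C'_\epsilon N^{2\epsilon}$, as required. The claim is proved in two steps.

\emph{Step 1: moving the base point.} Let $I=[0,T]$. We have $h_t=a_T\tilde h_{t/T}a_T^{-1}$, where $\tilde h_s:=\exp s(U_+-(T/N)^2U_-)$. For $\xi\in\R^2$ with $|\xi|\leq T^{1/4}$, set
\[
Z:=\xi_1X+\xi_2U_-,\qquad g_\xi:=a_T\exp\Big(\frac Z{2\ell T}\Big)a_T^{-1}.
\]
The $U_+$-component of $\Ad(\tilde h_{-s})Z$ has the form $\xi\cdot\mathbf c(s)$. As $T/N\leq\pi/K$, we have $\mathbf c(s)=(s,-s^2)+\mc O(K^{-2})$ for $|s|\leq3$. Near the identity, $(s,p)\mapsto\tilde h_sp$ is a diffeomorphism from $\R\times P$ to $G$. Decompose $\exp(\Ad(\tilde h_{-t/T})Z/(2\ell T))$ in this way, and conjugate by $a_T$. For $t\in3I$, this gives $g_\xi h_t=h_{t'}p$, where
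\[
t'=t+\frac{\xi\cdot\mathbf c(t/T)}{2\ell}+\mc O(\ell^{-2}T^{-1/2}),\qquad \Big|\frac{\mathrm dt'}{\mathrm dt}-1\Big|+|p|\lesssim\ell^{-1}T^{-3/4}.
\]
Moreover $|t'-t|\leq1$, because $T^{1/4}=o(\ell)$.

Cut $I$ into $K$ equal intervals $I_j$. Fix $z$, and set $W_j:=W_{5I_j}(z)$, $W:=\sum_jW_j$ and
\[
F_j(\xi):=\int_{I_j}f(zh_t)e^{2i\ell t}e^{-i\xi\cdot\mathbf c(t/T)}\dd t .
\]
Change variables from $t$ to $t'$ in $S_{I_j}(zg_\xi)$. By \eqref{eq:w}, the new integrand differs from that of $F_j(\xi)$ by $\mc O(T^{-1/2}w^{1/2})$, and the endpoints move by at most $1$. The Cauchy--Schwarz inequality then gives the first of the following estimates:
\begin{equation}\label{eq:compare}
|S_{I_j}(zg_\xi)-F_j(\xi)|\lesssim W_j^{1/2},\qquad W_{3I_j}(zg_\xi)\lesssim W_j,\qquad W\lesssim W_{3I}(zg_\xi).
\end{equation}
The other two follow from the same change of variables, since the intervals $5I_j$ lie in $2I$ and have bounded overlap. The constants do not depend on $K$.

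\emph{Step 2: decoupling.} Theorem \ref{thm:bd} and H\"older's inequality give
\[
\frac1{W^2}\int_{|\xi|\leq K^2}\Big|\sum_jF_j\Big|^6\dd\xi\leq C_\epsilon K^\epsilon\sum_j\frac1{W_j^2}\int_{\R^2}|F_j|^6\omega_K\dd\xi .
\]
Since $|F_j|^2\lesssim TW_j$, the region $|\xi|>T^{1/4}$ contributes at most $C_{\epsilon,K}W$ to the right-hand side. Elsewhere we may use \eqref{eq:compare}, because $K^2\leq T^{1/4}$. We find
\[
\int_{|\xi|\leq K^2}\frac{|S_I|^6}{W_{3I}^2}(zg_\xi)\dd\xi\leq C_\epsilon K^\epsilon\sum_j\int_{|\xi|\leq T^{1/4}}\frac{|S_{I_j}|^6}{W_{3I_j}^2}(zg_\xi)\,\omega_K\dd\xi+C_{\epsilon,K}W .
\]
Integrate over $z\in S\Sigma$. The translations $g_\xi$ preserve the measure, $\int\omega_K\lesssim K^4$, and $\int W\dd z\lesssim T$. Dividing by $K^4T$ yields \eqref{eq:step}.
\end{proof}

\subsection{Size of the weight}\label{ss:size}

\begin{proof}[Proof of Proposition \ref{prop:weighted}, item \emph{(ii)}]
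The function $v_{D,p}(z):=(Df)(za_N^{-1}p)$ lies in the representation spanned by the ladder. By Parseval's identity in $\theta$,
\[
\mc G=1+\sum_m\beta_m\rho_m,\qquad \beta_m:=\ell^2\sum_D\int_Pe^{-\ell|p|}|\langle v_{D,p},e_m\rangle|^2\dd p,
\]
and $\sum_m\beta_m\lesssim1$. The coordinates of $\Ad(p^{-1})Y-Y$ in the basis $Y,X,U_-$ are $\mc O(|p|e^{C|p|})$. Hence, by Lemma \ref{lem:symbols},
\[
\|(V+ib)v_{D,p}\|=\tfrac N2\|(\Ad(p^{-1})Y+2i\ell)Df\|\lesssim N(1+\ell|p|e^{C|p|}).
\]
Thus $\sum_m(m-b)^2\beta_m\lesssim N^2$, and so $\sum_{|m-b|>b/2}\beta_m\lesssim\ell^{-2}$.

If $g\in G$ is within $1/\ell$ of the identity, then $gR_\theta=R_{\theta'}p$ with $|p|\lesssim1/\ell$ and $\mathrm d\theta'/\mathrm d\theta\asymp1$. By \eqref{eq:w}, $\mc G(zg)\asymp\mc G(z)$. The standard heat kernel bounds therefore give $\mc G\lesssim e^{-\Delta/\ell^2}\mc G$. They also give $e^{-\Delta/\ell^2}\rho_m\lesssim\ell^2$, so the indices $|m-b|>b/2$ contribute a bounded amount. The same is true of the spectrum below $C_0$. Hence $\mc G\leq C+\mc G'$, with
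\[
\mc G':=C\sum_{|m-b|\leq b/2}\beta_m\,e^{-\Delta/\ell^2}\one_{[C_0,\infty)}(\Delta)\rho_m .
\]
By Proposition \ref{prop:l4}, item (ii), applied with $\Lambda=2^j\ell$ for $j\geq0$,
\[
\|e^{-\Delta/(2\ell^2)}\one_{[C_0,\infty)}(\Delta)\rho_m\|^2\lesssim(\ell+r^{3/2})/b .
\]
Finally, $e^{-\Delta/(2\ell^2)}$ has norm $1$ on $L^2$, and norm $\mc O(\ell)$ from $L^2$ to $L^\infty$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:berry}}

The hypothesis means that $r^{3/2}=o(b)$. By Proposition \ref{prop:l4}, $\limsup_k\|e_{b+n}\|_4\leq C$ for all $n\in\Z$, with $C$ independent of $n$. We take $\psi\geq0$ with $\int\psi=1$ in the definition of $\rho^\alpha_{m,N}$.

\begin{lemma}\label{lem:variance}
For all $\alpha,j\in\Z$, $\lim_{N\to\infty}\limsup_{k\to\infty}\|\rho^\alpha_{b+j,N}-\delta_\alpha\|=0$.
\end{lemma}

\begin{proof}
Split the spectrum of $\mc C$ at $C_0$ and at $b^2/N$. The lower part is finite-dimensional, and is handled by Lemma \ref{lem:que}. The middle part has norm $\mc O(N^{-1/4})+o(1)$, by Proposition \ref{prop:l4}, item (ii). The upper part has norm $\mc O(1/N)$, by \eqref{eq:smooth}.
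\end{proof}

The key point is that the $e_{b+n}$ have, in the limit, the fourth moments of independent complex Gaussian variables.

\begin{proposition}[Wick formula]\label{prop:wick}
For all $n_1,\dots,n_4\in\Z$,
\[
\int_{S\Sigma}e_{b+n_1}e_{b+n_2}\overline{e_{b+n_3}e_{b+n_4}}\to\delta_{n_1-n_3}\delta_{n_2-n_4}+\delta_{n_1-n_4}\delta_{n_2-n_3}.
\]
\end{proposition}

\begin{proof}
The integral vanishes unless $n_1+n_2=n_3+n_4$. Such quadruples are parametrized by
\[
s=n_1+n_2,\qquad \alpha=n_1-n_3,\qquad \beta=n_1-n_4,\qquad s+\alpha+\beta\in2\Z .
\]
We call these points of $\Z^3$ \emph{even}. The integrals are bounded, so it suffices to identify their limits $\mc T(s,\alpha,\beta)$ along any subsequence on which they all converge. Notice that $\mc T$ is symmetric in $\alpha,\beta$, and that
\begin{align}
\langle\rho^\alpha_{b+n},\rho^\alpha_{b+n'}\rangle&\to\mc T(n+n'-\alpha,\ \alpha,\ n-n'),\label{eq:gram1}\\
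\langle e_{b+n}e_{b+s-n},e_{b+n'}e_{b+s-n'}\rangle&\to\mc T(s,\ n-n',\ n+n'-s).\label{eq:gram2}
\end{align}

\emph{Step 1: the form of $\mc T$.} The integral of $\eta_\pm(e_{b+n_1}e_{b+n_2}\overline{e_{b+n_3}e_{b+n_4}})$ is zero. Take $n_1+n_2\pm1=n_3+n_4$, divide by $b$ and pass to the limit. For $s+\alpha+\beta$ odd, we get
\[
\mc T(s\pm1,\alpha\pm1,\beta\pm1)+\mc T(s\pm1,\alpha,\beta)=\mc T(s,\alpha\pm1,\beta)+\mc T(s,\alpha,\beta\pm1),
\]
with the same sign throughout. In other words, in each unit cube of $\Z^3$, the sum of $\mc T$ over the even vertices is the same on the two faces where $s$ is constant.

Subtract these relations for two cubes which are adjacent in the $\alpha$-direction. It follows that $\mc T(s,\alpha+2,\beta)-\mc T(s,\alpha,\beta)$ is unchanged under the four diagonal moves of $(s,\beta)$, and so depends only on $\alpha$. By \eqref{eq:gram1}, this difference is the limit of
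\[
\langle\rho^{\alpha+2}_{b+1+n},\rho^{\alpha+2}_{b+1+n'}\rangle-\langle\rho^\alpha_{b+n},\rho^\alpha_{b+n'}\rangle
\]
for every $n,n'$. Averaging over $n,n'$ and using Lemma \ref{lem:variance}, we see that it equals $\delta_{\alpha+2}-\delta_\alpha$. Hence $\mc T-\delta_\alpha-\delta_\beta$ is $2$-periodic in $\alpha$ and, by symmetry, in $\beta$. We can therefore write
\begin{equation}\label{eq:form}
\mc T(s,\alpha,\beta)=\delta_\alpha+\delta_\beta+H_0(s)+(-1)^\alpha H(s).
\end{equation}
The cube relation shows that $H_0$ is constant. The symmetry in $\alpha,\beta$ shows that $H(s)=0$ for odd $s$.

\emph{Step 2: positivity.} The matrices on the right of \eqref{eq:gram1} and \eqref{eq:gram2} are nonnegative. Test \eqref{eq:gram2} on the vectors $(1/N)_{1\leq n\leq N}$ and $((-1)^n/N)_{1\leq n\leq N}$, and let $N\to\infty$. This gives $H_0\geq0$ and $H\geq0$. Lemma \ref{lem:variance} and \eqref{eq:gram1} with $\alpha=0$ then force $H_0=0$. For $\alpha=1$, the matrix \eqref{eq:gram1} is $\delta_{n-n'}-H(n+n'-1)$. Summing over $|n|,|n'|\leq N$, dividing by $2N+1$ and letting $N\to\infty$, we obtain
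\begin{equation}\label{eq:bessel}
\sum_{s\in\Z}H(s)\leq1 .
\end{equation}

\emph{Step 3: $H$ vanishes.} The magnetic field is essential in this step: for a real Gaussian wave, $H(0)=1$ and the fourth moment is $3$.

Let $\mu_j^k$ be the spectral measure of the vector $e_{b+j}^2$ for the operator $A:=\frac12b^{-2}\eta_-\eta_+-1$. Let $T_n$ be the Chebyshev polynomials. By \eqref{eq:pair}, $T_n(A)e_{b+j}^2=e_{b+j+n}e_{b+j-n}+o_{L^2}(1)$. Hence, by \eqref{eq:form},
\[
\int T_n\dd\mu_j^k\to\mc T(2j,n,n)=2\delta_n+(-1)^nH(2j).
\]
These are the moments of the compactly supported measure $\mu_j$ which is the sum of twice the arcsine law on $[-1,1]$ and of an atom of mass $H(2j)$ at $-1$. So $\mu_j^k\to\mu_j$ weakly.

We now compare $\mu_j$ with $\mu_0$. Fix an eigenvalue $\lambda$ of $\mc C$, and let $f_m$ be the projection of $e_m^2$ onto the corresponding eigenspace. Projecting \eqref{eq:square} and taking norms, we get from \eqref{eq:eta} the exact relation
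\[
\big(\lambda+2m(2m+1)\big)\|f_m\|^2=\big(\lambda+(2m+2)(2m+1)\big)\|f_{m+1}\|^2 .
\]
If $f_b\neq0$, then $\lambda\geq-2b(2b-1)$, because $\eta_+\eta_-\geq0$. The ratio of the two coefficients increases with $\lambda$, so for all $i\geq0$,
\[
\|f_{b+i+1}\|^2\geq\frac{(2i+1)(4b+2i)}{(2i+2)(4b+2i+1)}\|f_{b+i}\|^2 .
\]
Moreover, the eigenvalues of $A$ on $f_b$ and on $f_{b+j}$ differ by $\mc O_j(1/b)$. Passing to the limit, we find for all $j\geq1$:
\[
\mu_j\geq\Big(\prod_{i=0}^{j-1}\frac{2i+1}{2i+2}\Big)\mu_0\geq\frac{\mu_0}{2j}.
\]
In particular, $H(2j)\geq H(0)/(2j)$. Since the harmonic series diverges, \eqref{eq:bessel} implies $H(0)=0$. The same argument, started from $b+j$ instead of $b$, gives $H(2j)=0$ for all $j\in\Z$. Thus $\mc T=\delta_\alpha+\delta_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:berry}]
(i) Up to complex conjugation and an isometry of $\R^2$, we have $u_k^z(y)=e_b(z\exp(Z_y/b))$, where, for $y=(y^1,y^2)$,
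\[
Z_y:=y^1X+y^2X_\perp=\tfrac12(y^1-iy^2)\eta_--\tfrac12(y^1+iy^2)\eta_+ .
\]
Apply Taylor's formula at order $j$. The $L^4(\mathrm dz)$-norm of the remainder is at most $\|(Z_y/b)^je_b\|_4/j!$, whose upper limit is at most $C|y|^j/j!$. As $k\to\infty$, the operators $\eta_\pm/b$ act on the $e_{b+n}$ as multiplication by $e^{\pm i\theta}$ acts on the $e^{in\theta}$. Under this correspondence, the Taylor polynomials converge to those of
\[
\varphi_y(\theta):=e^{-i(y^1\sin\theta+y^2\cos\theta)}.
\]
Apply Proposition \ref{prop:wick}, and then let $j\to\infty$. The limit in (i) is
\[
\langle\varphi_{y_1},\varphi_{y_3}\rangle\langle\varphi_{y_2},\varphi_{y_4}\rangle+\langle\varphi_{y_1},\varphi_{y_4}\rangle\langle\varphi_{y_2},\varphi_{y_3}\rangle,
\]
with scalar products in $L^2(\mathrm d\theta/2\pi)$. It remains to note that $\langle\varphi_y,\varphi_{y'}\rangle=\mc J(y,y')$.

(ii) As the ladder is orthonormal, the same expansion gives $\int u_k^z(y)\overline{u_k^z(y')}\dd z\to\mc J(y,y')$. Expand the square in (ii) and use (i). The limit in $k$ is the mean of $\mc J(y_1,y_2)^2$ over $|y_1|,|y_2|\leq R$, which tends to $0$ as $R\to\infty$.

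(iii) Let $\Phi_\lambda$ be the radial eigenfunction on the hyperbolic plane with eigenvalue $\lambda\geq0$ and $\Phi_\lambda(0)=1$. Averaging over balls of radius $\varrho\leq1$ multiplies the $\lambda$-eigenspace of $\Delta$ by the mean of $\Phi_\lambda$ over such a ball. The function $\Phi_\lambda'^2+\lambda\Phi_\lambda^2$ is nonincreasing. By Green's formula, this mean is therefore bounded by $\min(1,C\varrho^{-1}\lambda^{-1/2})$.

Split $\rho_b-1$ at $C_0$ and at $\Lambda^2:=b/\varrho_k$. The lower part tends to $0$ by Lemma \ref{lem:que}. By Proposition \ref{prop:l4}, the middle part tends to $0$ because $\Lambda=o(b)$, and the average of the upper part is $\mc O_{L^2}(1/(\varrho_k\Lambda))=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:transition}}

The extremal eigenfunctions are Gaussian beams along long magnetic circles.

\begin{proof}[Proof of Theorem \ref{thm:transition}]
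(i) This follows from Proposition \ref{prop:l4}, item (i), with $m=b$, by interpolation with $L^2$.

(ii) For the level \eqref{eq:landau}, $\sigma=-\nu(\nu-1)$ with $\nu:=b-n$. Set $\mathbf m:=\nu^{3/2}/b$, so that $\mathbf m_k\asymp1+\mathbf m$. We may assume that $\mathbf m\geq1$. Then $\nu$ is large and $\nu\leq b/2$.

The ladder starts at $e_\nu$, and $u_k\mapsto e_\nu$ is a linear isometry on the eigenspace. This space has dimension $|\chi(\Sigma)|(\nu-\frac12)\geq\nu$, see \cite[Proposition 2.8]{CL}. We can therefore choose $z_0$ and a normalized $u_k$ such that $|e_\nu(z_0)|^2\geq\nu$.

Let $\beta(t)$ be the coefficient of $e_\nu$ in the translate $u_k(\cdot\exp(tX))$. This is a matrix coefficient of the discrete series, given by the classical formula \cite[Chapter 5]{Perelomov}
\[
|\beta(t)|^2=\binom{2\nu+n-1}{n}\tanh^{2n}(t/2)\cosh^{-4\nu}(t/2).
\]
It is maximal at $t_0$, where $\cosh t_0=b/\nu\geq2$. By Stirling's formula, $|\beta(t_0)|^2\asymp\nu^{1/2}/b$. The second derivative of $\log|\beta|$ is $\mc O(\nu)$ near $t_0$, so the same estimate holds for $|t-t_0|\leq\tau:=\nu^{-1/2}$. Now $\beta(t)e_\nu(z_0)$ is a Fourier coefficient of $\theta\mapsto u_k(z_0R_\theta\exp(tX))$. Hence, for $|t-t_0|\leq\tau$,
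\begin{equation}\label{eq:circle}
\int_0^{2\pi}|u_k(z_0R_\theta\exp(tX))|\dd\theta\gtrsim\mathbf m^{1/2}.
\end{equation}

Let $x_0$ be the base point of $z_0$. On the hyperbolic plane, consider the radial function $\psi((t-t_0)/\tau)$ centered at a lift of $x_0$, where $\psi\geq0$ is a bump function supported in $[-1,1]$. Let $\Theta$ be its periodization on $\Sigma$. The annulus has area $\asymp\tau e^{t_0}\asymp1/\mathbf m$. Thus $\vol(\supp\Theta)\lesssim1/\mathbf m$, and \eqref{eq:circle} gives $\int|u_k|\Theta\gtrsim\mathbf m^{-1/2}$.

It remains to bound $\|\Theta\|$. In an orthonormal eigenbasis $(\phi_j)$ of $\Delta$, we have $\|\Theta\|^2\asymp\sum_j|\hat\psi(\lambda_j)|^2|\phi_j(x_0)|^2$, where $\hat\psi(\lambda)$ is the integral of the radial function against $\Phi_\lambda$. Trivially $|\hat\psi|\lesssim1/\mathbf m$. For $\lambda,t\geq1$, one has the standard bound $|\Phi_\lambda(t)|\lesssim\lambda^{-1/4}e^{-t/2}$. Applying it to the radial function and to its Laplacian, we get
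\[
|\hat\psi(\lambda)|\lesssim\tau e^{t_0/2}\lambda^{-1/4}(1+\tau^2\lambda)^{-1},\qquad\lambda\geq1 .
\]
The local Weyl bound $\sum_{\lambda_j\leq\lambda}|\phi_j(x_0)|^2\lesssim1+\lambda$ now yields $\|\Theta\|^2\lesssim\mathbf m^{-2}+\tau e^{t_0}\lesssim1/\mathbf m$. By the Cauchy--Schwarz inequality, $\int_{\supp\Theta}|u_k|^2\gtrsim1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:six}}

We choose the parameter $N$ in Proposition \ref{prop:weighted} according to the height $A$.

\begin{proof}[Proof of Theorem \ref{thm:six}]
First take $N=b^{5/7}$, so that $\ell=b^{2/7}$. Then $\ell^2(\ell+r^{3/2})\lesssim b$, and $\mc G$ is bounded. Hence $\|u_k\|_6^6\leq C_\epsilon b^\epsilon$ for all $\epsilon>0$. By Markov's inequality, this also proves the first estimate when $A^6\geq b^{4/7}$.

If $A^6\leq b^{4/7}$, take $N=A^6$. Then $\|\mc G'\|^2\lesssim N^{-1}+b^{-4/7}\lesssim A^{-6}$. Therefore
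\[
\vol\{|u_k|>A\}\leq\vol\{\mc G'>1\}+(C+1)^2A^{-6}\int_\Sigma|u_k|^6\mc G^{-2}\leq C_\epsilon A^{-6+6\epsilon}.
\]
Integrating in $A$ gives the uniform $L^p$ bounds for $p<6$.
\end{proof}

\end{document}
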